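# Sharp finiteness for isometric minimal immersions of closed surfaces into spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed Riemannian surface has only finitely many noncongruent isometric minimal immersions into $S^n$ for $n\le 6$. No condition on the normal bundle or the normal curvature is needed, and the statement fails for $n=7$. We give the optimal bound on the number of immersions into $S^4$, and the optimal bound on the dimension of the moduli space for every $n$. The same method proves Lawson's conjecture on minimal surfaces isometric to a minimal surface in $S^3$ when there is an umbilic point. We show that the conjecture is false in general.

## 1. Results

Let $M$ be a closed connected Riemannian surface, orientable or not. Let $\mathcal I_n$ be the set of congruence classes of isometric minimal immersions $M\to S^n$, not necessarily linearly full.

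The best finiteness results known to me are the following, for oriented $M$.

* Ramanathan [R] proved that $\mathcal I_3$ is finite.
* Vlachos [V1] proved that if $f\in\mathcal I_4$ has nontrivial normal bundle, then only finitely many elements of $\mathcal I_4$ have the same normal curvature function as $f$.
* Dajczer and Vlachos [DV] proved finiteness for full isotropic immersions into odd-dimensional spheres.
* Tsouri [T] proved finiteness in low codimension for metrics induced by pseudoholomorphic curves in $S^6$, under additional hypotheses.

**Theorem A.** *Let $m$ be the multiplicity of $2$ as an eigenvalue of $-\Delta$ on $M$.*

1. *$\#\mathcal I_4\le\max\{1,m/4\}$. Moreover $\#\mathcal I_4\le \max\{1,\operatorname{Area}(M)/2\}$.*
2. *$\#\mathcal I_6\le\max\{1,m^3/48\}$.*
3. *For $n\ge7$, the semialgebraic set $\mathcal I_n$ has dimension at most $\lfloor (n-5)/2\rfloor$.*

*The bound $m/4$ is attained for every positive multiple $m$ of $4$. The exponent $3$ in (2) is optimal. The bound in (3) is attained for every $n\geq 7$.*

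There is a more general statement for harmonic maps. Write $\partial=\partial/\partial z$ in a holomorphic coordinate, and let a dot denote the complex bilinear product. A harmonic map $f:M\to S^n$ is *isotropic of order $s\geq0$* if $\partial^jf\cdot\partial^jf=0$ for $1\le j\le s$. For a function $e$ on $M$, let $\mathcal M^s_n(e)$ be the set of congruence classes of such maps with $|df|^2=e$. Thus $\mathcal I_n=\mathcal M_n^1(2)$.

**Theorem B.** *Let $m=\dim\ker(\Delta+e)$.*

1. *If $n\le 2s+2$, then $\#\mathcal M^s_n(e)\le\max\{1,m/(2s+2)\}$.*
2. *If $n\le4s+2$, then $\mathcal M_n^s(e)$ is finite.*
3. *If $n\ge4s+3$, then $\dim\mathcal M^s_n(e)\le\lfloor (n-4s-1)/2\rfloor$. For all such $n,s$, equality holds on some flat torus with $e=2$.*

The theorem of [DV] is the finiteness assertion for $n=2s+1$.

Now let $g:N\to S^3$ be a minimal immersion of a simply connected surface. Index its associated family by $\omega\in S^1$, so that $\partial^2g_\omega\cdot\partial^2g_\omega=\omega\,\partial^2g\cdot\partial^2g$. Lawson [L] conjectured that, if the metric is not flat, every minimal immersion into a sphere inducing the same metric is congruent to
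$$a_1g_{\omega_1}\oplus\dots\oplus a_kg_{\omega_k},\qquad \textstyle\sum a_j^2=1. \tag{L}$$
Special cases are proved in [S, V2], and [T] lists the conjecture as open.

**Theorem C.**

1. *If $g$ has an umbilic point and is not totally geodesic, then every minimal immersion into a sphere inducing the same metric has the form* (L).
2. *There is a complete nonflat $g$ whose metric has an isometric minimal immersion into $S^7$ not of the form* (L).

Part (1) applies to the universal cover of every closed minimal surface of genus at least two in $S^3$.

**Method.** To each harmonic map we attach a pseudodifferential operator. The main point is that, on a closed surface, the operators of all maps with the same energy density commute. They are then meromorphic functions on one algebraic curve, and we count zeros and poles.

The flat connections and Hardy space splitting below come from the loop group theory of harmonic maps [U, Se]. The passage to a curve follows Schur and Burchnall–Chaundy (see [A]). For tori, Krichever and Nekrasov [KN] relate harmonic maps into spheres to Fermi curves. One step in §6 adapts an argument of Bryant [B].

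**Conventions.** We regard $S^n\subset S^{n+1}$. Two maps are congruent exactly when their kernels $K_f(x,y)=f(x)\cdot f(y)$ agree. A map into a sphere is harmonic with $|df|^2=e$ exactly when $\Delta f+ef=0$. Hence, as in [DW], $\mathcal M(e)=\bigcup_n\mathcal M_n^0(e)$ is the convex set of positive semidefinite $K\in\operatorname{Sym}^2\ker(\Delta+e)$ with $K(x,x)=1$. Each element is realized in $S^{m-1}$, and each $\mathcal M^s_n(e)$ is a semialgebraic subset. Brackets $\langle\,,\rangle$ denote Hermitian products.

## 2. Operators attached to a harmonic map

In this section $N$ is a simply connected Riemann surface. Let $\mathcal F$ be a set of harmonic maps from $N$ into spheres of arbitrary dimensions, all with the same energy density. Then $u=\partial f\cdot\bar\partial f$ does not depend on $f\in\mathcal F$, and the components $f_i$ solve
$$\partial\bar\partial\psi+u\psi=0. \tag{1}$$
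The maps $f$, the function $u$ and all solutions of (1) are real analytic. Equation (1) reduces mixed derivatives to derivatives of lower order, which gives:

**(Z)** A solution of (1) with $\partial^a\psi(x)=\bar\partial^a\psi(x)=0$ for all $a\ge0$, at one point $x$, vanishes identically.

### 2.1. Pseudodifferential operators

Fix a coordinate disc $O$. Let $\mathcal O$ be the ring of complex-valued real analytic functions on $O$, and $\mathbb F$ its fraction field. Let $\Psi=\mathbb F((\partial^{-1}))$ be the division ring of formal operators $X=\sum_{j\le k}X_j\partial^j$. We write $X_+$ for the differential part, $X_0$ for the coefficient of $\partial^0$, and $X^\dagger$ for the formal adjoint. Define
$$Y_f=\sum_i f_i\,\partial^{-1}\circ(\partial f_i)=-\sum_{a\ge1}(-1)^a(f\cdot\partial^af)\,\partial^{-a},\qquad Q_f=1-(1-Y_f)^{-1}.$$

**Lemma 1.** *The map $K_f\mapsto Y_f$ is affine and injective. If $f$ is isotropic of order $s$, then $\operatorname{ord}Y_f\le-2s-2$. Finally, $\partial\circ Y_f=Y_f^\dagger\circ\partial$.*

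*Proof.* The coefficients of $Y_f$ are linear in $K_f$. If $Y_f=Y_h$, then (Z) applies to the real function $K_f(\cdot,y)-K_h(\cdot,y)$ at each $y\in O$. By analyticity $K_f=K_h$.

Suppose that all products $\partial^af\cdot\partial^bf$ with $a+b=k-1$ are constant. Differentiating gives $\partial^af\cdot\partial^{k-a}f=(-1)^af\cdot\partial^kf$. These products vanish by symmetry if $k$ is odd, and by isotropy if $k\le2s$ is even. By induction, $f\cdot\partial^kf=0$ for $1\le k\le 2s+1$.

Since $f\cdot\partial f=0$, both sides of the last identity equal $\sum_i(\partial f_i)\partial^{-1}\circ(\partial f_i)$. ∎

**Lemma 2 (Schur).** *The centralizer of an element $C\in\Psi$ of nonzero order is commutative. If two of its elements have the same order, the ratio of their leading coefficients is killed by $\partial$.*

*Proof.* Inverting $C$ if necessary and adjoining a root of its leading coefficient, write $C=\Lambda^k$ with $\operatorname{ord}\Lambda=1$ and $k>0$. Suppose $X=c\Lambda^j+(\text{lower order})$ commutes with $C$. The coefficient of $\partial^{k+j-1}$ in $[C,X]$ gives $\partial c=0$. Subtracting $c\Lambda^j$ and repeating, we get $X=\sum_{i\le j}c_i\Lambda^i$ with all $\partial c_i=0$. ∎

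### 2.2. A Hilbert space that depends only on the energy density

Let $f:N\to S^n$ belong to $\mathcal F$. Put $\alpha=f(\partial f)^T$ and $\beta=(\bar\partial f)f^T=\alpha^*$. For $|\zeta|=1$, the operators
$$\delta=\partial+(1-\zeta)\alpha,\qquad \bar\delta=\bar\partial+(\zeta^{-1}-1)\beta$$
define a unitary connection on $N\times\mathbb C^{n+1}$, independent of the coordinate. It is flat, because
$$\partial\beta=\bar\partial\alpha=-[\alpha,\beta]=(\bar\partial f)(\partial f)^T-uff^T.$$
Let $G_\zeta:N\to U(n+1)$ be the trivialization with $\partial(Gv)=G\delta v$ and $\bar\partial(Gv)=G\bar\delta v$, normalized to be $I$ at a base point. Using the probability Haar measure on $S^1$, define
$$F:N\to L^2(S^1,\mathbb C^{n+1}),\qquad F(x)(\zeta)=G_\zeta(x)f(x).$$
This map is real analytic and $\|F\|=1$. It solves (1), since $\bar\delta f=\zeta^{-1}\bar\partial f$ and $\delta\bar\delta f=-uf$.

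Let $H$ be the closed span of $F(N)$, which equals that of $F(O)$. For $x\in O$ put
$$H_+(x)=\overline{\operatorname{span}}\{\partial^aF(x):a\ge0\},\qquad H_-(x)=\overline{\operatorname{span}}\{\bar\partial^aF(x):a\ge1\}.$$
Let $L^2=L^2_+\oplus L^2_-$ be the splitting into nonnegative and negative powers of $\zeta$. The formulas for $\delta$, $\bar\delta$ and $\bar\delta f$ show that
$$H_\pm(x)\subset G(x)L^2_\pm. \tag{2}$$

**Lemma 3.** *We have an orthogonal splitting $H=H_+(x)\oplus H_-(x)$, and $\langle\partial^aF,F\rangle=0$ for $a\ge1$. The kernel $\langle F(y),F(x)\rangle$ does not depend on $f\in\mathcal F$.*

*Proof.* Orthogonality follows from (2). If $v\in H$ is orthogonal to both summands, then $\langle F(\cdot),v\rangle=0$ by (Z), so $v=0$.

The constant term of the polynomial $\delta^af$ in $\zeta$ is $(\partial+\alpha)^af$. Also $f\cdot(\partial+\alpha)v=\partial(f\cdot v)$ for every $v$. Hence $\langle\partial^aF,F\rangle=\partial^a(f\cdot f)=0$.

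The solution $\langle F(\cdot),F(x)\rangle$ of (1) therefore has value $1$ at $x$, and all its pure derivatives vanish there. By (Z) it depends only on $u$. ∎

We may thus identify the spaces $H$, and the maps $F$, belonging to the different $f\in\mathcal F$. Each $f$ defines a contraction of this one space:
$$U_f=\Pi\,\zeta^{-1}|_H,$$
where $\Pi$ is the orthogonal projection onto $H$ in the $L^2$ space of $f$. Let $\mathcal A$ be the unital complex algebra generated by the $U_f$, without taking adjoints or closures. Let $\mathcal B\subset\Psi$ be the unital complex algebra generated by the $Q_f$.

### 2.3. The symbol map

**Lemma 4.** *There is an anti-isomorphism $\sigma:\mathcal A\to\mathcal B$ with $\sigma(U_f)=Q_f$. For $A\in\mathcal A$ and $D\in\mathcal O[\partial]$ we have, at every point of $O$,*
$$AH_-\subset H_-,\qquad A\,DF\equiv(D\sigma(A))_+F \pmod{H_-}. \tag{3}$$
*In particular,*
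$$\langle A\,DF,F\rangle=(D\sigma(A))_0. \tag{4}$$

*Proof.* On polynomials $v\in\mathcal O^{n+1}[\zeta]$ define
$$Sv=\frac{v(\zeta)-v(0)}{\zeta},\qquad Wv=\frac{v(\zeta)-v(1)}{1-\zeta}.$$
Evaluation on monomials gives $W=-(S+S^2+\cdots)$, and hence $S=-(W+W^2+\cdots)$. The definition of $\delta$ gives $W\delta v=\delta Wv+\alpha\,v(1)$. Therefore
$$W\delta^{a+1}f=\delta W\delta^af+(\partial f\cdot\partial^af)f.$$
The coefficient of $\partial^{-1}$ in $\partial^aY_f$ is $\partial f\cdot\partial^af$, so
$$(\partial^{a+1}Y_f)_+=\partial\circ(\partial^aY_f)_++\partial f\cdot\partial^af.$$
Write $D(\delta)$ for $D$ with $\partial$ replaced by $\delta$. Since $Wf=0$, induction yields $WD(\delta)f=(DY_f)_+(\delta)f$. Iterating and summing, we obtain
$$SD(\delta)f=(DQ_f)_+(\delta)f. \tag{5}$$

By (2) and Lemma 3, $\Pi$ maps $G(x)L^2_-$ into $H_-(x)$. Thus (2) and (5) prove (3) for the pair $(U_f,Q_f)$. By composition, (3) and (4) hold for any pair $(A,X)$ in which $A$ is a noncommutative polynomial in the $U_f$ and $X$ is the reversed polynomial in the $Q_f$.

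It remains to show that $A=0$ if and only if $X=0$. If $X=0$, then $AH\subset H_-(x)\perp F(x)$ for all $x\in O$, so $A=0$. If $X\neq0$ has order $-k$, then $\langle A\partial^kF,F\rangle$ is its leading coefficient, so $A\ne0$. ∎

**Lemma 5.**

* (a) *The operator $I-U_f^*U_f$ has finite rank.*
* (b) *If some $Q_h\ne0$, then every nonzero $A\in\mathcal A$ has infinite rank, and $Q_f\neq0$ for all $f\in\mathcal F$.*

*Proof.* (a) It suffices to show that $\zeta^{-1}H$ lies in $H$ plus a finite-dimensional space. Fix $x$ and apply $G(x)^{-1}$, so that $H_\pm\subset L^2_\pm$. By (5), $\zeta^{-1}H_+\subset H_++\zeta^{-1}\mathbb C^{n+1}$.

Let $T$ be multiplication by $\zeta^{-1}$ on $L^2_-$, a unilateral shift of multiplicity $n+1$. If $v_1$ is the coefficient of $\zeta^{-1}$ in $v$, then $T^*v=\zeta v-v_1$. We compute
$$T^*\bar\delta v=\bar\delta T^*v+(f\cdot v_1)\bar\delta f,\qquad T^*\bar\delta f=0.$$
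By induction $T^*H_-\subset H_-$, so $E=L^2_-\ominus H_-$ is $T$-invariant. The Beurling–Lax–Halmos theorem [H] gives $\dim(E\ominus TE)\le n+1$. Since $TH_-\perp TE$, we get $TH_-\subset H_-\oplus(E\ominus TE)$.

(b) Suppose $A\ne0$ has finite rank. Then the maps $A\partial^aF$ are linearly dependent over $\mathcal O$, so $ADF=0$ for some $D\ne0$. Hence $U_h^jA\,\partial^aDF=0$, and (4) gives $(\partial^aD\sigma(A)Q_h^j)_0=0$ for all $a,j\geq0$. But $Q_h$ has negative order, so we can choose $a,j$ to make this operator have order exactly $0$. This is a contradiction.

Taking $A=I$ shows that $\dim H=\infty$. By (a), no $U_f$ is zero. ∎

**Lemma 6.** *Suppose that $\mathcal B$ is commutative and some $Q_h\ne0$. Let $\mathcal K\subset\Psi$ be the fraction field of $\mathcal B$. Then all nonzero elements of $\mathcal K$ have even order. Two elements of the same order have leading coefficients proportional over $\mathbb C$.*

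*Proof.* The anti-automorphism $X\mapsto\partial^{-1}X^\dagger\partial$ fixes each $Y_f$ by Lemma 1. It therefore fixes the commutative field $\mathcal K$ that they generate. Comparing leading terms shows that all orders are even.

Let $\sigma(A)$ have order $-k$ and leading coefficient $\kappa=\langle A\partial^kF,F\rangle$. Then
$$\bar\partial\kappa=\langle A\bar\partial\partial^kF,F\rangle+\langle A\partial^kF,\partial F\rangle.$$
The first term vanishes by (3): for $k=0$ we have $\bar\partial F\in H_-$, and for $k\geq1$ we have $\bar\partial\partial^kF=-\partial^{k-1}(uF)$. The second term is $\kappa\langle F,\partial F\rangle=0$. So leading coefficients in $\mathcal K$ are meromorphic functions. Now apply Lemma 2 with $C=Q_h$. ∎

## 3. Commutativity on a closed surface

Let $N$ be the universal cover of $M$, and let $\mathcal F$ consist of the lifts of the maps in $\mathcal M(e)$, assumed nonempty. Let $\Gamma$ be the group of orientation-preserving deck transformations. It acts cocompactly.

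**Proposition 7.** *The algebra $\mathcal B$ is commutative.*

*Proof.* For each $f$, the connection of §2.2 is $\Gamma$-invariant. Hence $G_\zeta(\gamma x)=\rho_\zeta(\gamma)G_\zeta(x)$ with $\rho_\zeta(\gamma)\in U(n+1)$. Multiplication by $\rho_\zeta(\gamma)$ sends $F(x)$ to $F(\gamma x)$, so it defines a unitary action of $\Gamma$ on $H$ that does not depend on $f$. This multiplication commutes with $\zeta^{-1}$ and with $\Pi$. Thus every $U_f$ commutes with $\Gamma$.

*Step 1: finitely many $\Gamma$-orbits span a dense subspace of $H$.* By interior elliptic estimates and cocompactness, there is a constant $C>0$ with $\sup|d\psi|\le C\sup|\psi|$ for all bounded solutions of (1) on $N$. Choose $x_1,\dots,x_k$ whose orbits form a $(2C)^{-1}$-dense set.

If $v\in H$ is orthogonal to all $F(\gamma x_i)$, then $\psi=\langle F(\cdot),v\rangle$ is a bounded solution vanishing on this set. So $\sup|\psi|\le\frac12\sup|\psi|$, and $v=0$.

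*Step 2: $\mathcal A$ satisfies a polynomial identity.* The algebra $M_d(\mathbb C)$ satisfies the standard multilinear identity of degree $2d$, and none of lower degree (Amitsur–Levitzki [Ro]). Fix one $f:M\to S^n$. The linear span of $\Gamma$ acts on $H$ by restrictions of matrix multiplications, so it satisfies the standard identity of degree $2n+2$. By separate weak continuity of multiplication, so does its weak closure $\mathcal R$.

By the type decomposition [Ta, Ch. V], a von Neumann algebra containing no copy of $M_{n+2}(\mathbb C)$ is a finite direct sum of matrix algebras over abelian von Neumann algebras. Hence $\mathcal R$ is a finitely generated module over its center $\mathcal Z$. By Step 1, finitely many vectors, say $d$, generate the separable space $H$ under $\mathcal Z$.

In the direct integral decomposition of $H$ that diagonalizes $\mathcal Z$, almost all fibers therefore have dimension at most $d$. Operators commuting with $\mathcal Z$ act fiberwise [Ta, §IV.8], so they satisfy the standard identity of degree $2d$. The elements of $\mathcal A$ are such operators.

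*Step 3.* By Lemma 4, the domain $\mathcal B$ satisfies a polynomial identity. We may assume that some $Q_h\ne0$. Posner's theorem, in the form given in [Ro], says that a prime ring with a polynomial identity becomes finite-dimensional over the fraction field of its center after central localization. So there is a nontrivial relation $\sum c_jQ_h^j=0$ with the $c_j$ central in $\mathcal B$.

If all nonzero $c_j$ had order $0$, the nonzero terms would have distinct orders and could not cancel. Thus $\mathcal B$ has a central element of nonzero order. By Lemma 2, $\mathcal B$ is commutative. ∎

## 4. The algebraic curve

**Theorem 8.** *Suppose that $\mathcal M(e)$ has more than one element. Then there are a compact Riemann surface $\Sigma$, an antiholomorphic involution $\tau$ of $\Sigma$, a point $p\ne\tau p$, an even integer $r\ge2$, and an injective affine map $f\mapsto y_f$ from $\mathcal M(e)$ to the nonconstant meromorphic functions on $\Sigma$, such that:*

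* (a) *$r\deg y_f\le n+1$ if $f$ maps into $S^n$;*
* (b) *$y_f$ vanishes at $p$ to order at least $(2s+2)/r$ if $f$ is isotropic of order $s$;*
* (c) *$\overline{y_f\circ\tau}=1-y_f$.*

*Proof.* By Lemma 1 some $Y_h$ is nonzero, so by Lemma 5(b) all are. By Proposition 7 and Lemma 6, the orders of the nonzero elements of $\mathcal K$ form a group $r\mathbb Z$ with $r\ge2$ even. Moreover, a complex subspace of $\mathcal K$ whose nonzero elements have orders in $[a,b]$ has dimension at most $(b-a)/r+1$.

*The degree bound.* Let $f$ map into $S^n$. Put $d=n+1$ and $Y=Y_f$. We claim that
$$r\,[\mathcal K:\mathbb C(Y)]\le d. \tag{6}$$

For $D\in\mathbb F[\partial]$, the part of $YD$ of negative order is $\sum_{i=1}^df_i\partial^{-1}\circ b_i$, where $b_i=D^\dagger(\partial f_i)$. By linear algebra there is a nonzero $B\in\mathbb F[\partial]$ of order at most $d$ with $B^\dagger b_i=0$ for all $i$. Then $YDB$ is a differential operator. By induction there are nonzero $B_k\in\mathbb F[\partial]$ of order at most $kd$ with $Y^jB_k\in\mathbb F[\partial]$ for $0\le j\le k$.

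Let $X_1,\dots,X_l\in\mathcal K$ be linearly independent over $\mathbb C(Y)$. They lie in the skew field of fractions of the Ore domain $\mathbb F[\partial]$ (see [CDK]). So there is a nonzero $D\in\mathbb F[\partial]$ with all $DX_i\in\mathbb F[\partial]$.

The elements $X_iY^j$ with $0\le j\le k$ span a complex vector space of dimension $l(k+1)$. For each nonzero $X$ in this space, $DXB_k$ is a nonzero differential operator. Hence
$$-\operatorname{ord}D-kd\le\operatorname{ord}X\le\max_i\operatorname{ord}X_i.$$
It follows that $l(k+1)\le kd/r+O(1)$ as $k\to\infty$. This proves (6).

So $\mathcal K$ is the field of meromorphic functions on a compact Riemann surface $\Sigma$. Let $y_f$ be the function corresponding to $Y_f$. The discrete valuation $-\operatorname{ord}/r$ is the order of vanishing at a point $p\in\Sigma$. Now (6) gives (a), and Lemma 1 gives (b) and injectivity.

*The involution.* Let $\phi$ be a complex polynomial with $\phi(Q_1,\dots,Q_l)=0$, where $Q_i=\sigma(U_i)$ are among the generators $Q_f$. For large $k$, define the polynomial
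$$\tilde\phi(t)=(t_1\cdots t_l)^k\,\bar\phi(t_1^{-1},\dots,t_l^{-1}).$$
By Lemma 4, $\phi(U)=0$, and so $\bar\phi(U^*)=0$. Multiply on the right by $(U_1\cdots U_l)^k$. Commutativity and Lemma 5(a) show that $\tilde\phi(U)$ has finite rank. By Lemma 5(b) it is zero. Thus $\bar\phi(Q_1^{-1},\dots,Q_l^{-1})=0$. The converse follows by applying this argument to $\tilde\phi$.

Hence $Q_f\mapsto Q_f^{-1}$ extends to an antilinear involution of the field $\mathcal K$. It has the form $y\mapsto\overline{y\circ\tau}$ for an antiholomorphic involution $\tau$ of $\Sigma$. Since $Y_f=Q_f/(Q_f-1)$, we get (c). Finally $y_f(p)=0$ and $y_f(\tau p)=1$, so $p\neq\tau p$. ∎

## 5. Proofs of Theorems A and B

### The upper bounds

We may assume that $\mathcal M(e)$ has more than one element. Let $\mathfrak d_f$ be the polar divisor of $y_f$. Its support avoids $p$ and $\tau p$.

The $y_f$ span a finite-dimensional space, so there is a smallest divisor $\mathfrak d$ dominating all $\mathfrak d_f$. At each point of $\mathfrak d$, the top polar coefficient of $y_f$ is a nonzero affine function on the convex set $\mathcal M(e)$. Hence $\mathfrak d=\mathfrak d_h$ for generic $h$, and Theorem 8(a) gives
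$$r\deg\mathfrak d\le m. \tag{7}$$
In particular, only finitely many divisors $\mathfrak d_f$ occur.

Put $k=\lceil(2s+2)/r\rceil$. For $f,h\in\mathcal M_n^s(e)$, the difference $y=y_f-y_h$ satisfies $\overline{y\circ\tau}=-y$. It vanishes to order at least $k$ at $p$, and therefore also at $\tau p$.

Consider the maps in $\mathcal M_n^s(e)$ with a given polar divisor $\mathfrak d'$. Their differences lie in the real vector space
$$V=\{y\in L(\mathfrak d'-kp-k\,\tau p):\ \overline{y\circ\tau}=-y\},$$
where $L(\cdot)$ denotes the Riemann–Roch space. Since $V\cap iV=0$,
$$\dim_{\mathbb R}V\le\max\{0,\deg\mathfrak d'-2k+1\}\le\max\Big\{0,\ \frac{n-4s-3}{r}+1\Big\}.$$
If $n\le4s+2$, then $V=0$. So $f$ is determined by $\mathfrak d_f$, which proves B(2). If $n\geq4s+3$, then $r\geq2$ gives $\dim V\le\lfloor(n-4s-1)/2\rfloor$. This proves the bounds in B(3) and A(3).

Now let $n\le2s+2$. The even number $r\deg\mathfrak d_f$ lies between $2s+2$ and $2s+3$, so it equals $2s+2$. For $f\ne h$, counting the zeros of $y_f-y_h$ gives
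$$r\deg\max(\mathfrak d_f,\mathfrak d_h)\ge4s+4.$$
So $\mathfrak d_f$ and $\mathfrak d_h$ have disjoint supports. With (7), this proves B(1) and the first bound in A(1).

For $s=1$ and $n=6$ we have $4\le r\deg\mathfrak d_f\le7$. Put $d=\deg\mathfrak d$. If $r=2$, there are at most $\binom d2+\binom d3\le d^3/6\le m^3/48$ possible divisors $\mathfrak d_f$. If $r\ge4$, there are at most $d\le m/4\le m^3/48$. This proves A(2).

For the area bound, take $f\in\mathcal I_4$ and a real $\psi$ with $\Delta\psi=-2\psi$. The function $t\psi$ is harmonic on the three-dimensional minimal cone $(t,x)\mapsto tf(x)$. Apply the mean value inequality [MS] to $(t\psi)^2$ in the unit ball centered at $f(x)$:
$$\psi(x)^2\le\frac3{4\pi}\int_0^2t^4\,dt\int_M\psi^2=\frac{24}{5\pi}\int_M\psi^2.$$
An orthonormal basis of the eigenspace therefore satisfies $\sum\psi_i(x)^2\le24/(5\pi)<2$. Integrating gives $m<2\operatorname{Area}(M)$, which completes A(1).

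### Sharpness

Give $\mathbb R^2/(2\pi\mathbb Z)^2$ the metric $\frac R2|dx|^2$. Choose $\xi_1,\dots,\xi_\ell\in\mathbb Z^2=\mathbb Z[i]$, distinct up to sign, with $|\xi_j|^2=R$. For positive weights with $\sum w_j=1$, the map
$$x\mapsto\big(\sqrt{w_j}\,e^{i\xi_j\cdot x}\big)_{j=1}^{\ell}\in S^{2\ell-1}$$
is harmonic with $e=2$. Its kernel determines the pairs $\pm\xi_j$ and their weights. Viewing the $\xi_j$ as complex numbers, the map is isotropic of order $s$ exactly when
$$\textstyle\sum_jw_j\xi_j^{2a}=0\qquad(1\le a\le s). \tag{8}$$

For $R=5^{k-1}$, the two-squares formula gives $m=4k$. Each of the $k$ sets $\{\pm\xi,\pm i\xi\}$ yields an element of $\mathcal I_3\subset\mathcal I_4$, so $m/4$ is attained. Any three of these sets give three antipodal pairs $\pm\xi^2$. Two choices of signs give a triangle containing $0$ in its interior. Hence $\#\mathcal I_5\ge2\binom k3$, and the exponent in A(2) is optimal.

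Finally, let $n\geq4s+3$ and $\ell=\lfloor(n+1)/2\rfloor$. If the numbers $\xi_j^2/R$ were the $\ell$-th roots of unity, then (8) and $\sum w_j=1$ would be $2s+1$ independent real equations with the positive solution $w_j=1/\ell$. Independence and the existence of a positive solution persist under small perturbations. Rational points are dense in the unit circle, so after clearing denominators we may take $\xi_j\in\mathbb Z[i]$. The resulting family has dimension $\ell-2s-1=\lfloor(n-4s-1)/2\rfloor$. ∎

## 6. Proof of Theorem C

### Part (1)

Let $f$ be a minimal immersion inducing the same metric as $g$. Take a coordinate disc $O_1$ containing an umbilic. Let $\nu$ be the unit normal of $g$, and put $\varphi=\partial^2g\cdot\nu$ and $q=\varphi^2=\partial^2g\cdot\partial^2g$. Choose a subdisc $O$ on which the holomorphic function $q$ has no zeros. Apply §2 to $\mathcal F=\{f,g\}$, realizing $H$ in the $L^2$ space of $g$.

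The Frenet equations are $\partial(\partial g/u)=\varphi\nu/u$ and $\partial\nu=-(\varphi/u)\bar\partial g$. Define
$$P=\frac1u\,\partial\circ\frac u\varphi\,\partial\circ\frac u\varphi\,\partial\circ\frac1u\,\partial=q^{-1}\partial^4+\cdots.$$
These equations and (1) give $Pg=g$, and likewise $Pg_\omega=\omega g_\omega$.

We have $\delta^ag=\partial^ag$ for $a\le3$, and $\delta^4g=\partial^4g-(1-\zeta)qg$. Hence $PF=\zeta F$. Thus $\zeta H\subset H$, $U_g^*=\zeta|_H$, and $U_g\,DPF=DF$ for all $D$. By (4), $Q_g=P^{-1}$. The same argument for $g_\omega$ gives $Q_{g_\omega}=\omega Q_g$. Formula (4) also gives
$$\langle U_f\,\zeta^iDF,\ \zeta^jF\rangle=(DP^iQ_fP^{-j})_0\qquad(i,j\ge0). \tag{9}$$

*Step 1: $Q_f$ commutes with $P$.* Otherwise let $\kappa\partial^{-k}$ be the leading term of $PQ_fP^{-1}-Q_f$. Conjugation preserves leading terms, so
$$P^jQ_fP^{-j}=Q_f+j\kappa\,\partial^{-k}+(\text{order}<-k).$$
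Take $i=j$ and $D=\partial^k$ in (9). At each point the left side is bounded in $j$, while the right side is $(\partial^kQ_f)_0+j\kappa$. This is a contradiction.

*Step 2: $Q_f=\sum_{l\ge1}c_lQ_g^l$ formally, with $c_l\in\mathbb C$.* By Lemma 6, we can successively subtract constant multiples of powers of $Q_g$, which has order $-4$. If the claim fails, we reach an element $\sigma(A)$ of order $-4j-2$. Then $P^j\sigma(A)=\kappa\partial^{-2}+\cdots$. Comparing $\sigma(A)^2$ with $Q_g^{2j+1}$ by Lemma 6 gives $\kappa^2=cq$ for a constant $c\ne0$. By (3),
$$\langle A\zeta^j\partial^aF,\partial F\rangle=0\quad(a\le2),\qquad\langle A\zeta^j\partial^3F,\partial F\rangle=\kappa u.$$

The vector $u\,\partial^3g+q\,\bar\partial g$ has zero bilinear product with $\partial g$. On $O$ it therefore lies in the span of $g,\partial g,\partial^2g$. Since $\partial^aF=G\partial^ag$ for $a\le3$, we obtain
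$$\kappa u^2+q\chi=0,\qquad\text{where }\chi=\langle A\zeta^j\,\Pi(G\bar\partial g),\partial F\rangle.$$
Thus $cu^4=q\chi^2$ on $O$. Both sides are real analytic on $O_1$, so the identity holds there. At the umbilic $q=0$ and $u>0$, a contradiction.

*Step 3.* The vectors $\zeta^jF(x)$, $j\ge0$, are orthonormal. Also $(P^k)_0=0$ for $k\ne0$. So (9) gives $\langle U_f\zeta^iF,\zeta^jF\rangle=c_{i-j}$, where $c_l=0$ for $l\le0$. This triangular Toeplitz matrix is a contraction. Hence $b(t)=\sum c_lt^l$ maps the unit disc holomorphically into itself, with $b(0)=0$.

By the Herglotz representation theorem there is a probability measure $\mu$ on $S^1$ with
$$\frac1{1-b(t)}=\int\frac{d\mu(\omega)}{1-\omega t}.$$
Substituting $t=Q_g$ gives $Y_f=\int Y_{g_\omega}\,d\mu$, coefficient by coefficient. By (Z), as in Lemma 1, $K_f=\int K_{g_\omega}\,d\mu$.

It follows that any real linear relation $\sum a_if(x_i)=0$ implies $\sum a_ig_\omega(x_i)=0$ for all $\omega\in\operatorname{supp}\mu$. So the components of these $g_\omega$ lie in the finite-dimensional span of the components of $f$. They are eigenfunctions of $P$ with eigenvalue $\omega$. Hence $\mu$ has finite support, and $f$ has the form (L). ∎

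### Part (2)

Use the Jacobi elliptic functions with $k^2=\frac12$, and put $v=\operatorname{dn}^2x$. Then $\frac12\le v\le1$, $\operatorname{cn}^2x=2v-1$, and $v'^2=4v(1-v)(v-\frac12)$. The equation
$$\psi''+2v\psi=t\psi$$
holds for $(\psi,t)=(\operatorname{sn},\frac12)$, $(\operatorname{cn},1)$ and $(\operatorname{dn},\frac32)$. It also holds with $t=\frac14$ for
$$\eta=\sqrt w\,\exp\Big(\frac{i\sqrt{15}}8\int_0^x\frac{dx}{w}\Big),\qquad w=\tfrac54-v,$$
because $\frac12ww''-\frac14w'^2+(2v-\frac14)w^2=\frac{15}{64}$. Define maps on $\mathbb R^2$ by
$$g=\big(\operatorname{sn}x\;e^{iy/\sqrt2},\ \operatorname{cn}x\;e^{iy}\big)\in\mathbb C^2,$$
$$f=\Big(\tfrac4{\sqrt{15}}\operatorname{Re}\eta\;e^{iy/2},\ \tfrac4{\sqrt{15}}\operatorname{Im}\eta\;e^{iy/2},\ \tfrac1{\sqrt3}\operatorname{cn}x\;e^{iy},\ \sqrt{\tfrac25}\operatorname{dn}x\;e^{i\sqrt{3/2}\,y}\Big)\in\mathbb C^4.$$
Then $f_{xx}+f_{yy}=-2vf$, the vectors $f_x$ and $f_y$ are orthogonal in $\mathbb R^8$, and
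$$|f|^2=\tfrac{16}{15}w+\tfrac13(2v-1)+\tfrac25v=1,\qquad |f_y|^2=\tfrac4{15}w+\tfrac13(2v-1)+\tfrac35v=v.$$
Taking the Laplacian of $|f|^2=1$ gives $|f_x|^2=v$. The same identities hold for $g$. So $g$ and $f$ are minimal immersions into $S^3$ and $S^7$, both inducing the complete nonflat metric $v(dx^2+dy^2)$.

Both fundamental forms of $g_\omega$ are invariant under translation in $y$. Hence $g_\omega(x,y)=e^{y\Omega}g_\omega(x,0)$ for some $\Omega\in\mathfrak{so}(4)$, with eigenvalues $\pm ia,\pm ib$. Compute $|\Omega|^2$ in the adapted orthonormal frame of $g_\omega$. Only the metric, its connection and $|\nu_y|^2=(1-K)v$ enter, where $K$ is the Gauss curvature. So $a^2+b^2$ does not depend on $\omega$, and it equals $\frac12+1=\frac32$.

Suppose some $g_\omega$ were a summand of $f$. Its components would be linear combinations of those of $f$. Since $g_\omega$ is linearly full, this forces $a^2,b^2\in\{\frac14,1,\frac32\}$. No two of these numbers, equal or distinct, have sum $\frac32$. Hence $f$ is not of the form (L). ∎

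## References

[A] S. A. Amitsur, *Commutative linear differential operators*, Pacific J. Math. 8 (1958), 1–10.

[B] R. L. Bryant, *Minimal surfaces of constant curvature in $S^n$*, Trans. Amer. Math. Soc. 290 (1985), 259–271.

[CDK] S. Carpentier, A. De Sole, V. G. Kac, *Some algebraic properties of differential operators*, arXiv:1201.1992.

[DV] M. Dajczer, Th. Vlachos, *Isometric deformations of isotropic surfaces*, arXiv:1507.01907.

[DW] M. do Carmo, N. Wallach, *Minimal immersions of spheres into spheres*, Ann. of Math. 93 (1971), 43–62.

[H] P. R. Halmos, *Shifts on Hilbert spaces*, J. Reine Angew. Math. 208 (1961), 102–112.

[KN] I. Krichever, N. Nekrasov, *Novikov–Veselov symmetries of the two-dimensional $O(N)$ sigma model*, arXiv:2106.14201.

[L] H. B. Lawson, *Some intrinsic characterizations of minimal surfaces*, J. Analyse Math. 24 (1971), 151–161.

[MS] J. H. Michael, L. M. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973), 361–379.

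[R] J. Ramanathan, *Rigidity of minimal surfaces in $S^3$*, Manuscripta Math. 60 (1988), 417–422.

[Ro] L. H. Rowen, *Polynomial Identities in Ring Theory*, Academic Press, 1980.

[S] M. Sakaki, *Minimal surfaces with the Ricci condition in 4-dimensional space forms*, Proc. Amer. Math. Soc. 121 (1994), 573–577.

[Se] G. Segal, *Loop groups and harmonic maps*, in Advances in Homotopy Theory, Cambridge Univ. Press, 1989.

[Ta] M. Takesaki, *Theory of Operator Algebras I*, Springer, 1979.

[T] A.-S. Tsouri, *Isometric deformations of pseudoholomorphic curves in the nearly Kähler sphere $\mathbb S^6$*, arXiv:2208.01686.

[U] K. Uhlenbeck, *Harmonic maps into Lie groups (classical solutions of the chiral model)*, J. Differential Geom. 30 (1989), 1–50.

[V1] Th. Vlachos, *Isometric deformations of minimal surfaces in $S^4$*, arXiv:1202.6503.

[V2] Th. Vlachos, *Exceptional minimal surfaces in spheres*, arXiv:1108.5834.
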